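\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ta}{\theta}
\newcommand{\ti}{\widetilde}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\FP}{\mathbf P}
\newcommand{\e}{\mathbf e}
\newcommand{\cs}{\mathsf c}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
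\newcommand{\sS}{\mathsf S}

\begin{document}
\title[Strong rarefaction waves of the VPB system]{Stability and sharp decay of rarefaction waves of arbitrary strength for the Vlasov-Poisson-Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov-Poisson-Boltzmann system for ions with slab symmetry, where the electron density is an increasing function of the potential. We prove that every non-vacuum Riemann solution of the quasineutral Euler system made of one or two genuinely nonlinear rarefaction waves is time-asymptotically stable. There is no restriction on the wave strength or on the ratio of the far-field temperatures, and the perturbation may have polynomial velocity tails. For smooth localized perturbations we find the exact order of convergence: for every $1\le p\le\infty$, the $L^p_x$ distance to the centred wave is bounded from above and from below by multiples of $t^{-\frac12(1-\frac1p)}\log t$. Both results also hold for the Boltzmann equation without force.
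\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Problem}
Rarefaction waves of any strength are stable for compressible viscous fluids \cite{MN92,NYZ}. The kinetic stability theorems known to us restrict the strength. In this paper we remove the restriction, and determine the rate of convergence, for the Vlasov-Poisson-Boltzmann (VPB) system
\begin{equation}\label{VPB}
F_t+\xi_1F_x-\phi_xF_{\xi_1}=Q(F,F),\qquad -\phi_{xx}=\rho-\rho_e(\phi),\qquad \rho=\int_{\R^3}F\,d\xi .
\end{equation}
Here $F(t,x,\xi)\ge0$ is the distribution of the ions, $x\in\R$, $\xi\in\R^3$, and $Q=Q^+-Q^-$ is the hard sphere operator
\[
Q(f,g)=\int_{\R^3\times\mathbb S^2_+}|(\xi-\xi_*)\cdot n|\,\big[f(\xi_*')g(\xi')-f(\xi_*)g(\xi)\big]\,d\xi_*dn,
\]
with $\xi'=\xi-[(\xi-\xi_*)\cdot n]n$ and $\xi_*'=\xi+\xi_*-\xi'$. On the electron density we only assume:
\begin{itemize}
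\item[$(\mathcal A)$] $\rho_e$ is smooth on an open interval, with $\rho_e>0$ and $\rho_e'>0$.
\end{itemize}
We write $\Phi=\rho_e^{-1}$. We take the gas constant to be one, so that the Maxwellian with parameters $U=(\rho,u,\ta)\in\R^5$ is $M_U=\rho(2\pi\ta)^{-3/2}e^{-|\xi-u|^2/2\ta}$. The data are
\begin{equation}\label{data}
F(0)=F_0,\qquad F_0\to M_{U_\pm}\ \text{ and }\ \phi\to\Phi(\rho_\pm)\quad\text{as }x\to\pm\infty .
\end{equation}

\subsection{Macro-micro decomposition and balance laws}
A function of $\xi$ is \emph{microscopic} if its moments against $1,\xi,|\xi|^2$ vanish. This property is preserved by $\pa_\xi$. Following \cite{LY,LYY}, we write $F=M+G$ with $M=M_{U(t,x)}$ and $G$ microscopic. For $V=(V_\rho,V_u,V_\ta)\in\R^5$ put $M'V=V\cdot\nabla_UM$. Let $\FP_0$ be the projection onto $\{M'V\}$ along the microscopic functions, $\FP_1=1-\FP_0$, and $Lg=L_Ug=Q(M,g)+Q(g,M)$. Define $A,\CB,\CC$, which depend on $U$, by
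\[
\FP_0(\xi_1M'V)=M'AV,\qquad \FP_0(\xi_1g)=M'\CB g,\qquad \CC V=\FP_1(\xi_1M'V).
\]
With $\e=(0,1,0,0,0)$, the kinetic equation becomes
\begin{gather}
U_t+AU_x+\phi_x\e+\CB G_x=0,\label{mac}\\
G_t+\FP_1(\xi_1G_x)-\phi_xG_{\xi_1}+\CC U_x=LG+Q(G,G).\label{mic}
\end{gather}
Put $D=\pa_t+u_1\pa_x$, $\Pi[g]=\int\xi_1\xi g\,d\xi$ and $q[g]=\frac12\int\xi_1|\xi-u|^2g\,d\xi$. Then \eqref{mac} reads
\begin{equation}\label{bal}
D\rho+\rho u_{1x}=0,\quad \rho Du+\big((\rho\ta)_x+\rho\phi_x\big)e_1=-\Pi[G_x],\quad \tfrac32\rho D\ta+\rho\ta u_{1x}=-q[G_x],
\end{equation}
and the entropy $s=\frac32\ln\ta-\ln\rho$ satisfies $\rho\ta Ds=-q[G_x]$. Let $A_0=\operatorname{diag}(\ta/\rho,\rho,\rho,\rho,3\rho/2\ta)$. Then $A_0A$ is symmetric, $\CC V=0$ if and only if $(V_u,V_\ta)=0$, and for microscopic $g$
\begin{equation}\label{dual}
V\cdot A_0\CB g=\ta\int\frac{g\,\CC V}{M}\,d\xi .
\end{equation}

\subsection{Quasineutral Euler equations and rarefaction waves}
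Setting $G=0$ and $\phi=\Phi(\rho)$ in \eqref{mac} gives the quasineutral Euler system. Its pressure is $P=\rho\ta+\int^\rho\varrho\,\Phi'(\varrho)d\varrho$, and its sound speed is given by $\cs^2=\frac53\ta+\rho\Phi'(\rho)$. Fix an entropy value $\bar s$. Along the isentrope $s=\bar s$ define $\mathsf h(P)$ by $\mathsf h'=1/(\rho\cs)$. We use the coordinates and speeds
\[
Z=(z_1,\dots,z_5)=(u_1-\mathsf h(P),\,s,\,u_1+\mathsf h(P),\,u_2,\,u_3),\qquad
\la_{1,3}=u_1\mp\cs(P,\bar s),\quad\la_2=\la_4=\la_5=u_1 .
\]
The $\la_i$ depend only on $z_1,z_3$. The Euler system takes the form
\begin{equation}\label{Euler}
z_{i,t}+\la_iz_{i,x}+(z_2-\bar s)\sum_{j=1,3}\mathsf a_{ij}(Z)z_{j,x}=0,\qquad \mathsf a_{ij}=0\ \text{ unless } i\in\{1,3\}.
\end{equation}
For $i=1,3$ we have $\pa\la_i/\pa z_i=(\rho\cs)'/2\cs$, where the prime is $d/d\rho$ along the isentrope. We assume:
\begin{itemize}
\item[$(\mathcal R)$] There is a state $U_\circ$ such that $U_-,U_\circ,U_+$ have entropy $\bar s$ and $u_2=u_3=0$, and
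\[
\rho_\circ\le\min\rho_\pm,\qquad z_3(U_\circ)=z_3(U_-),\qquad z_1(U_\circ)=z_1(U_+).
\]
The interval $[\rho_\circ,\max\rho_\pm]$ lies in the range of $\rho_e$, and $(\rho\cs)'>0$ on it.
\end{itemize}
This says that the Riemann solution $U^R(x/t)$ consists of a genuinely nonlinear $1$-rarefaction from $U_-$ to $U_\circ$ and a genuinely nonlinear $3$-rarefaction from $U_\circ$ to $U_+$. Either wave may be absent.

On the $i$-wave, $z_i=\zeta_i(\la_i)$ for $\la_i\in[\la_i^-,\la_i^+]$, with $\zeta_i$ smooth and $\zeta_i'>0$. Let $\chi_i$ be nondecreasing from $0$ to $1$, with $\chi_i'$ a unimodal Schwartz function. If both waves are present, we require $\chi_1=1$ on $[-1,\infty)$ and $\chi_3=0$ on $(-\infty,1]$. For $\eps>0$ let
\begin{equation}\label{Burgers}
\la^r_{i,t}+\la_i^r\la^r_{i,x}=0,\qquad \la_i^r(0,x)=\la_i^-+(\la_i^+-\la_i^-)\chi_i(\eps x),\qquad i=1,3 .
\end{equation}
The smooth rarefaction wave $U^r(t,x)$ is the solution of \eqref{Euler} with $Z=(\zeta_1(\la_1^r),\bar s,\zeta_3(\la^r_3),0,0)$. A single $3$-wave with $\chi_3=(1+\tanh)/2$ is the profile considered by Duan and Liu \cite{DL}.

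\subsection{The main results}
A weight $w(\xi)$ is \emph{admissible} if either $w=\lr\xi^k$ with $k\ge6$, or $w=M_{U_*}^{-1/2}$ for a constant state with $2\ta_*>\max\ta_\pm$. Let $L^2_w$ have the norm $\|wf\|_{L^2_\xi}$, and let $\|f\|_{H^N_w}=\sum_{j+|\beta|\le N}\|w\,\pa_x^j\pa_\xi^\beta f\|_{L^2_{x,\xi}}$. The constants below depend on $\rho_e$, $U_\pm$, $\chi_i$ and $w$.

\begin{theorem}\label{thm1}
Assume $(\mathcal A)$ and $(\mathcal R)$, and let $w$ be admissible. There are $\eps_0,C_0>0$ such that if $F_0\ge0$ and
\[
\eps+\|F_0-M_{U^r(0)}\|_{H^2_w}\le\eps_0,
\]
then \eqref{VPB}, \eqref{data} has a unique global solution with $F-M_{U^r}\in C([0,\infty);H^2_w)$ and $\lr\xi^{1/2}(F-M_{U^r})\in L^2_{\rm loc}([0,\infty);H^2_w)$. It satisfies $F\ge0$,
\begin{equation}\label{stab}
\sup_{t\ge0}\big\{\|F-M_{U^r}\|_{H^2_w}+\|\phi-\Phi(\rho^r)\|_{H^2}\big\}\le C_0\big(\|F_0-M_{U^r(0)}\|_{H^2_w}+\eps^{1/4}\big),
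\end{equation}
and
\begin{equation}\label{conv}
\lim_{t\to\infty}\sup_{x\in\R}\big\{\|F(t,x)-M_{U^R(x/t)}\|_{L^2_w}+|\phi(t,x)-\Phi(\rho^R(x/t))|\big\}=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Assume in addition that $U_-\ne U_+$. There are $\eps_1\in(0,\eps_0]$ and $C_1>0$ such that if
\[
\eps+\|\lr x(F_0-M_{U^r(0)})\|_{H^5_w}\le\eps_1,
\]
then for all $1\le p\le\infty$ and all $t\ge t_*(\eps)$,
\begin{equation}\label{rate}
C_1^{-1}\,t^{-\frac12(1-\frac1p)}\log t\le\|F(t)-M_{U^R(\cdot/t)}\|_{L^p_x(L^2_w)}\le C_1\,t^{-\frac12(1-\frac1p)}\log t .
\end{equation}
The upper bound also holds for $\|\phi(t)-\Phi(\rho^R(\cdot/t))\|_{L^p}$.
\end{theorem}

\begin{remark}\rm
Theorem 1.1 of \cite{DL} treats one wave in a Gaussian norm, and gives no rate. It requires $\frac12\sup\ta^r<\ta_*<\inf\ta^r$, which forces $\ta_+<2\ta_-$ and $\rho_+<2\sqrt2\,\rho_-$. It also requires the whole wave to lie within a distance $\eta_0$ of $U_*$, and $\rho_e\rho_e''\le(\rho_e')^2$. The last condition implies $(\rho\cs)'>0$, but it fails, for instance, for $\rho_e=(1-\phi/m)^{-m}$ with $m\ge1/2$, for which $(\rho\cs)'>0$ still holds. None of the three conditions is needed here, and the Gaussian weight of \cite{DL} is admissible. In contrast with \cite{DL}, our norms contain no time derivatives.
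\end{remark}

\begin{remark}\rm
Both theorems hold for the Boltzmann equation without force: set $\phi=\Phi=0$ and delete the field terms from the proofs. Shocks, contact discontinuities and vacuum are not treated.
\end{remark}

\subsection{Literature}
The stability of rarefaction waves for the Boltzmann equation is due to Liu, Yang, Yu and Zhao \cite{LYYZ}. Duan and Liu extended it to \eqref{VPB} in \cite{DL}, after treating the Navier-Stokes-Poisson system in \cite{DL2}. Later works cover the bipolar system \cite{LWYZ,LWW}, planar waves \cite{WW} and non-cutoff kernels \cite{De}. To our knowledge, all of them limit the variation of the temperature. A condition of the same kind occurs in the Euler limit \cite{GJJ}. The splitting of the collision operator used to handle slowly decaying tails goes back to Caflisch \cite{Ca} and to Gualdani, Mischler and Mouhot \cite{GMM}. Duan and Li \cite{DLi} combined it with the macro-micro decomposition for small-amplitude Euler flows.

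The rates known to us for viscous systems concern weak waves. Szepessy and Zumbrun \cite{SZ} found error waves of mass $O(\log t)$ and height $O(t^{-1/2}\log t)$ for strictly parabolic systems. He, Huang, Liu and Xu obtained algebraic $L^p$ rates without localization \cite{HHLX1,HHLX2}. The work closest to Theorem \ref{thm2} is that of Duan, Huang, Li and Xu \cite{DHLX}. For a weak wave of the Navier-Stokes-Fourier system they prove an $O(\log t)$ bound in $L^1$ and the rate $t^{-12/25}$ in $L^\infty$. Our $L^1$ estimate uses the same four devices as theirs: a derivative correction of the characteristic components, exponential weights, an interaction functional of Glimm type (cf.\ \cite{BB}), and Nash's inequality. We carry this scheme to strong waves and to the kinetic level, reach the endpoint rate, and prove the matching lower bound.

\subsection{Key points of the proof}
\begin{itemize}
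\item We replace the weight $1/M$ by $1/(M+\delta\lr\xi^{-12})+\delta w^2$. Its logarithmic derivative in $U$ is bounded, whatever the temperature. The operator $L$ is still coercive, and the fluid and kinetic parts are orthogonal up to $o(1)$ as $\delta\to0$. This is a way of encoding Caflisch's splitting in a single norm.
\item We multiply the relative entropy by a large power of the density of the wave. Genuine nonlinearity is then the only convexity needed. Related weights appear in \cite{KV,Le,HHLX2}.
\item One energy inequality, with derivatives scaled almost parabolically, serves for both theorems. It reduces the rate to an $L^1$ bound.
\item The fan produces entropy at the rate $1/t$. What is produced before time $\sqrt t$ is still within distance $O(\sqrt t)$ of one particle path at time $t$. This gives the lower bound.
\end{itemize}

Section 2 constructs the profile, and Section 3 contains the a priori estimates. Sections 4 and 5 prove Theorem \ref{thm1}, and Section 6 proves Theorem \ref{thm2}. The facts about the collision operator are proved in the Appendix.

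\medskip\noindent{\it Notations.} We write $\pa=\pa_x$. For functions of $\xi$, $|g|=\|wg\|_{L^2_\xi}$ and $|g|_\pm=|\lr\xi^{\pm1/2}g|$. The $L^2_x$ norms of these quantities, and of functions of $x$, are denoted by $\|\cdot\|$ and $\|\cdot\|_\pm$. All states lie in a fixed small compact neighbourhood of the range of $U^R$, on which $\ta<2\ta_*$ in the Gaussian case. The constants $c$, $C$ and those in $\lesssim$ do not depend on $\eps$, on time, or on the parameters $T,\ga$ introduced below.

\section{Rarefaction waves of the quasineutral Euler system}

Let $T$ be large, $T\le1/\eps$, and put $\tau=t+T$. We round off the corners of $U^r$ at the scale $\sqrt\tau$. Let $\varrho\ge0$ be an even mollifier supported in $[-1,1]$, and $\varrho_\tau=\tau^{-1/2}\varrho(\cdot/\sqrt\tau)$. Define $\bar U$ by
\[
\bar Z=\big(\zeta_1(\varrho_\tau*\la_1^r),\,\bar s,\,\zeta_3(\varrho_\tau*\la_3^r),\,0,\,0\big),\qquad
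\bar\phi=\Phi(\bar\rho),\qquad \bar r=\bar U_t+A(\bar U)\bar U_x+\bar\phi_x\e .
\]
We write $\bar u$ for $\bar u_1$ and $\bar\la_i=\la_i(\bar Z)$.

\begin{lemma}\label{prof}
$(i)$ We have $\bar z_{1,x},\bar z_{3,x}\ge0$, and the support of $\bar z_{1,x}$ lies to the left of that of $\bar z_{3,x}$.

$(ii)$ We have $\|\bar U_x\|_{L^1}\lesssim1$, $\|\lr{x/\tau}\bar U_x\|_{L^\infty}\lesssim\tau^{-1}$, and for $j\ge0$, $1\le p\le\infty$,
\[
\|\lr{x/\tau}\pa^j(\bar U_{xx},\bar r)\|_{L^p}\lesssim\tau^{-(j+3-1/p)/2}.
\]

$(iii)$ We have $\|\lr{x/T}(\bar U-U^r)(0)\|_{H^5}\lesssim\eps^{1/2}$. If $T=1/\eps$, then $\|\bar U-U^r\|_{H^2}\lesssim\eps^{1/4}$ for all $t$. For $t\ge1$, $\|\bar U-U^R(\cdot/t)\|_{L^p}\le C_\eps t^{-\frac12(1-\frac1p)}$.
\end{lemma}

\begin{proof}
If both waves are present, they are separated in $U^r$ by a gap of length at least $c\tau>2\sqrt\tau$. This gives $(i)$, and it suffices to study one solution $\la$ of \eqref{Burgers}, with data $\la_0$.

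At $x=y+t\la_0(y)$ we have $\la_x=\la_0'/(1+t\la_0')\lesssim\tau^{-1}$ and $\lr{x/\tau}\lesssim1+|y|/\tau$. As $\la_x$ is unimodal, $\|\la_{xx}\|_{L^1}\lesssim\tau^{-1}$. Moreover $|y|\la_0'\lesssim1$, $\int|y\la_0''|dy\lesssim1$ and $|\la_{xx}|dx\le|\la_0''|dy$. Hence
\[
\|\lr{x/\tau}\la_x\|_{L^\infty}+\|\lr{x/\tau}\la_{xx}\|_{L^1}\lesssim\tau^{-1}.
\]
So $\mathsf m(x)=\tau^{-1/2}\int_{|y-x|\le\sqrt\tau}|\la_{xx}|dy$ satisfies $\|\lr{x/\tau}\mathsf m\|_{L^p}\lesssim\tau^{-(3-1/p)/2}$. Since $\varrho$ is even, $\pa_t\varrho_\tau=\pa^2\hat\varrho_\tau$ for some $\hat\varrho\in C_c^\infty$ supported in $[-1,1]$. For $\bar\la=\varrho_\tau*\la$ we get
\[
\bar\la_t+\bar\la\bar\la_x=\hat\varrho_\tau*\la_{xx}-\frac12\iint\varrho_\tau(x-y)\varrho_\tau(x-y')\big(\la(y)-\la(y')\big)\big(\la_x(y)-\la_x(y')\big)dydy' .
\]
The last two factors are $O(\tau^{-1/2})$ and $O(\tau^{1/2}\mathsf m)$. Putting further derivatives on the kernels gives $|\pa^j\bar\la_{xx}|+|\pa^j(\bar\la_t+\bar\la\bar\la_x)|\lesssim\tau^{-j/2}\mathsf m$. The chain rule now yields $(ii)$.

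By Taylor's formula, $\|\lr{x/T}\pa^j(\bar\la-\la)(0)\|\lesssim T\|\lr{x/T}\pa^{j+2}\la_0\|\lesssim\eps^{j+1/2}$. For all $t$, $\bar\la-\la$ is $O(1)$ in $L^1$ and $O(\tau^{-1/2})$ in $L^\infty$, and $\|\la_x\|_{H^1}\lesssim\eps^{1/2}$. Finally, by $L^1$ contraction, $\la$ stays within $C/\eps$ of the centred fan in $L^1$. Both have Lipschitz constant at most $1/t$, so their $L^\infty$ distance is $O((\eps t)^{-1/2})$. These facts give $(iii)$.
\end{proof}

We call $\pa^i\bar U$ $(i\ge1)$ and $\pa^{i-2}\bar r$ $(i\ge2)$ \emph{profile factors} of order $i$. By $(ii)$, a product $f$ of profile factors of total order $i$ satisfies
\begin{equation}\label{pf}
\|f\|_{L^\infty}\lesssim\tau^{-(i+1)/2},\qquad\text{and, if }i\ge2,\quad\|\lr{x/\tau}f\|_{L^p}\lesssim\tau^{-(i+1-1/p)/2}.
\end{equation}

\section{The a priori estimates}

Let $\sG(t,U)=(1-e^{tL})L^{-1}\CC$. It solves $\sG_t=L\sG-\CC$ with $\sG(0)=0$. By Lemma \ref{corr}, it is smooth in $(U,\xi)$, uniformly in $t$. Put
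\[
\ti U=U-\bar U,\qquad\ti\phi=\phi-\bar\phi,\qquad\bar G=\sG(t,\bar U)\bar U_x,\qquad\ti G=G-\bar G .
\]
Other quantities with a tilde are defined in the same way. We treat two settings at once:
\[
{\rm(I)}\ \ N=2,\ \sigma=0,\ \ell=1;\qquad\qquad{\rm(II)}\ \ N=5,\ \sigma=1,\ \ell=\tau^{-\frac12+\kappa},\ \kappa=\tfrac1{30}.
\]
With $\om=(1+\sigma x^2/\tau^2)^{1/2}$ and $j^*=\min\{j,N-1\}$, define
\begin{align*}
\sE&=\sum_{j\le N}\ell^{-2j^*}\|\om\pa^j\ti U\|^2+\sum_{j+|\beta|\le N}\ell^{-2j^*}\|\om\pa^j\pa_\xi^\beta\ti G\|^2,\\
\sD&=\sum_{1\le j\le N}\ell^{-2(j-1)}\|\om\pa^j\ti U\|^2+\sum_{j+|\beta|\le N}\ell^{-2j^*}\|\om\pa^j\pa_\xi^\beta\ti G\|_+^2 .
\end{align*}
The a priori assumption, for a small constant $\ga$, is
\begin{equation}\label{aps}
\sE\le\ga^2\ell,\qquad\tau^{-1/2}\le\ga\ell .
\end{equation}
The second condition holds once $T$ is large. We abbreviate
\[
\sS=\sD^{1/2}+\tau^{-3/4},\qquad\sR=\ga\sD^{1/2}+\tau^{-3/4}.
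\]

\begin{proposition}\label{main}
If $\ga$ is small, there is a functional $\CE$ with $c\sE\le\CE\le C(\sE+\tau^{-5/2})$ such that, under \eqref{aps},
\begin{equation}\label{energy}
\frac{d\CE}{dt}+\frac\sigma\tau\CE+c\sD\le C\Big(\frac\sigma\tau\|\ti U\|^2+\tau^{-4/3}\sE^{1/3}+\tau^{-3/2}\Big).
\end{equation}
\end{proposition}

\subsection{The perturbed system}
The operator $\CK=(-\pa^2+\rho_e'(\phi))^{-1}$ is self-adjoint and positive. It maps $L^\infty$ to $W^{1,\infty}$, $L^2$ to $H^2$ and $H^{-1}$ to $H^1$. The last two bounds persist with the weight $\om$, because $|\om_x|\le\om/\tau$. The Poisson equation gives $\phi_x=\CK\rho_x$, $\phi_t=\CK\rho_t$ and
\begin{equation}\label{Poi}
-\ti\phi_{xx}+\rho_e(\phi)-\rho_e(\bar\phi)=\ti\rho+\bar\phi_{xx},\qquad\pa^i\ti\phi=\CK(\pa^i\ti\rho+r_3^i)\quad(i\ge1),
\end{equation}
where $r_3^i=\pa^{i+2}\bar\phi-[\pa^{i-1},\rho_e'(\phi)]\ti\phi_x-\pa^{i-1}\{(\rho_e'(\phi)-\rho_e'(\bar\phi))\bar\phi_x\}$. Hence, for $j\le N$, the pair $(V,g)=\pa^j(\ti U,\ti G)$ solves
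\begin{equation}\label{lin}
\begin{aligned}
&V_t+AV_x+\e\,\CK V_{\rho,x}+\CB g_x=r_1,\\
&g_t+\FP_1(\xi_1g_x)-\phi_xg_{\xi_1}+\CC V_x-Lg=r_2,
\end{aligned}
\end{equation}
with coefficients evaluated at $U$, and with right-hand sides
\begin{align*}
r_1^j={}&-\pa^j\{(A(U)-A(\bar U))\bar U_x+\CB\bar G_x+\bar r\}-[\pa^j,A]\ti U_x-[\pa^j,\CB]\ti G_x-\e\,\CK r_3^{j+1},\\
r_2^j={}&\pa^j\{Q(G,G)+(L\bar G-\CC\bar U_x-\bar G_t)-\FP_1(\xi_1\bar G_x)+\phi_x\bar G_{\xi_1}\}\\
&+[\pa^j,L]\ti G+[\pa^j,\FP_0]\xi_1\ti G_x+[\pa^j,\phi_x]\ti G_{\xi_1}-[\pa^j,\CC]\ti U_x .
\end{align*}
The choice of $\bar G$ gives
\[
L\bar G-\CC\bar U_x-\bar G_t=(L_U-L_{\bar U})\bar G-(\CC(U)-\CC(\bar U))\bar U_x-(\bar U_t\cdot\nabla_U\sG)\bar U_x-\sG\bar U_{tx}.
\]

A \emph{fluid factor} of order $i\le N$ is one of $\pa^i\ti U$, $\pa^i\ti\phi$, $\pa^i\ti\phi_x$. A \emph{kinetic factor} of order $i$ is $\pa^i\pa_\xi^\beta\ti G$ with $i+|\beta|\le N$. Such a factor is \emph{low} if $i+|\beta|\le(N+1)/2$, where $\beta=0$ for fluid factors.

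\begin{lemma}\label{fac}
Assume \eqref{aps}, and let $f$ be a fluid or kinetic factor of order $i$. Then
\begin{gather}
\|\om f\|\lesssim\ga\ell^{i^*+1/2},\qquad\|f\|_{L^\infty}\lesssim\ga\ell^{i+1}\ \ (f\text{ low}),\label{f1}\\
\|\om f\|\lesssim\ell^{i-1}\sS\ \ (f\text{ fluid},\ i\ge1),\label{f2}\\
\|\om f\|_+\lesssim\ell^{i^*}\sS\ \ (f\text{ kinetic}),\qquad\sup_x|f|_+\lesssim\ell^{i+1/2}\sS\ \ (f\text{ kinetic and low}).\label{f3}
\end{gather}
Moreover $\|(U_t,U_x,\phi_t,\phi_x)\|_{L^\infty}\lesssim\ga\ell^2$, and for $j+|\beta|\le N$,
\begin{equation}\label{rem}
\|\om r_1^j\|+\|\om\pa_\xi^\beta r_2^j\|_-\lesssim\ell^{j^*+1}\sR .
\end{equation}
\end{lemma}

\begin{proof}
For $\ti U$ and $\ti G$, the bounds \eqref{f1}--\eqref{f3} follow from the definitions and $\|f\|_{L^\infty}^2\le2\|f\|\|f_x\|$. Assume them for $\ti\phi$ for the moment.

Leibniz' rule writes $r_1^j+\e\CK r_3^{j+1}$, $\pa_\xi^\beta r_2^j$ and $r_3^{j+1}$ as sums of products of factors with bounded coefficients. The numbers $i+|\beta|$ of the fluid and kinetic factors in a product add up to at most $N+1$, so all but the largest are low. We put the largest, of order $i_1$, in $L^2$ with the weight $\om$, and all other factors in $L^\infty$. By \eqref{pf} and \eqref{aps}, profile factors obey the $L^\infty$ bound in \eqref{f1}. Let $i_2$ be the total order of the other factors. Three types of product occur.

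(a) \emph{There is a kinetic factor.} Then there are at least two factors, and $i_1+i_2\ge j$. By \eqref{bil}, at most one factor must be measured in $|\cdot|_+$. Use \eqref{f3} for that factor if it is kinetic, and otherwise for any one kinetic factor. Use \eqref{f1} for the rest. The result is $\ell^{i_1^*}\sS\cdot\ga\ell^{i_2+1}$ or $\ga\ell^{i_1^*+1/2}\cdot\ell^{i_2+1/2}\sS$. Both are at most $\ga\ell^{j^*+1}\sS$.

(b) \emph{There is a fluid factor but no kinetic one.} Then there are at least two factors, and $i_1+i_2\ge j+1$. If $i_1\ge1$, we get $\ell^{i_1-1}\sS\cdot\ga\ell^{i_2+1}\le\ga\ell^{j+1}\sS$. If $i_1=0$, the order $i_2$ is carried by profile factors, and we get $\ell^{1/2}\tau^{-(j+2)/2}\le\ell^{j+1}\tau^{-3/4}$.

(c) \emph{There are only profile factors.} Their total order is at least $j+2$, and \eqref{pf} gives $\ell^{j+1}\tau^{-3/4}$.

This proves \eqref{rem}. We return to $\ti\phi$. Since $\rho_e(\phi)-\rho_e(\bar\phi)$ is $\ti\phi$ times a function bounded below, \eqref{Poi} gives
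\begin{equation}\label{phi0}
\|\om\ti\phi\|_{H^2}\lesssim\|\om\ti\rho\|+\tau^{-5/4},\qquad\|\ti\phi\|_{W^{1,\infty}}\lesssim\ga\ell .
\end{equation}
For $i\ge1$, $r_3^i$ contains fewer than $i$ derivatives of $\ti\phi$, so we can use induction on $i$ in \eqref{Poi}. We do so first in $L^\infty$ for low $i$, where $\|r_3^i\|_{L^\infty}\lesssim\ga\ell^{i+2}$. We then do so in $L^2$ for $i\le N$. There (b) and (c) give $\|\om r_3^i\|\lesssim\ell^i\sR$, and the same count with \eqref{f1} in place of \eqref{f2} gives $\|\om r_3^i\|\lesssim\ga\ell^{i+1/2}$. This proves \eqref{f1} and \eqref{f2} for $\ti\phi$. The bounds on $U_t$ and $\phi_t$ follow from \eqref{mac} and $\phi_t=\CK\rho_t$.
\end{proof}

Let $K$ be a large constant, to be fixed in Lemma \ref{ent}. Put
\[
b=\om\bar\rho^{K/2},\qquad(V^j,g^j)=b\,\pa^j(\ti U,\ti G).
\]
We have $|b_t|+|b_x|\lesssim b/\tau$. From the equation for $b\CK f_x$ we get $\|b\CK f_x-\CK(bf)_x\|\lesssim\tau^{-1}\|bf\|$. By Lemma \ref{fac},
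\begin{equation}\label{comm}
\tau^{-1}\big(\|V^j\|+\|g^j\|_+\big)\lesssim\ell^{j^*+1}\sR ;
\end{equation}
for $V^0$ this uses $\tau^{-1}\ell^{1/2}\le\ell\tau^{-3/4}$. So $(V^j,g^j)$ solves \eqref{lin} with right-hand sides whose unweighted norms obey \eqref{rem}. Also, $\pa(V^j,g^j)$ differs from $(V^{j+1},g^{j+1})$ by a term bounded as in \eqref{comm}. The same holds for $\xi$-derivatives.

\subsection{Energy estimates on the linear system}
For small $\delta>0$ let
\[
W(U,\xi)=\frac1{M_U+\delta\lr\xi^{-12}}+\delta w^2,\qquad|g|_W^2=\int g^2W\,d\xi,\qquad|g|_{W+}^2=\int\lr\xi g^2W\,d\xi .
\]
Until $\delta$ is fixed, $c$, $C$ and $\lesssim$ are independent of $\delta$, and $o(1)$ tends to zero with $\delta$. The next lemma is proved in the Appendix.

\begin{lemma}\label{wt}
Let $g$ be microscopic, and let $\pi$ be a polynomial of degree at most three with bounded coefficients. For small $\delta$,
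\begin{gather}
c\lr\xi^{12}+\delta w^2\le W\le C_\delta w^2,\qquad|\nabla_UW|+\lr\xi^{-1}|\nabla_\xi W|\le C_\delta W,\qquad|M'V|_{W+}\le C|V|,\label{W1}\\
-\int gW\,Lg\,d\xi\ge c|g|_{W+}^2,\label{W2}\\
\Big|\int(M'V+g)\,\pi\,(MW-1)\,d\xi\Big|+\Big|\int Lg\;\pi\,(MW-1)\,d\xi\Big|\le o(1)\big(|V|+|g|_{W+}\big).\label{W3}
\end{gather}
\end{lemma}

In particular $|M'V+g|_W\sim|V|+|g|_W$ uniformly in $\delta$, because $V$ is given by moments of $M'V+g$. For a small $\kappa_0>0$, define
\begin{gather*}
E_0=\frac12\int(V\cdot A_0V+V_\rho\CK V_\rho)\,dx,\qquad E_1=\frac12\int\ta|g|_W^2\,dx,\qquad J=\int V_x\cdot A_0\CB g\,dx,\\
E_2=\frac12\int(\ta|M'V+g|_W^2+V_\rho\CK V_\rho)\,dx,\qquad E_3=J+\kappa_0\int V_{u_1}V_{\rho,x}\,dx .
\end{gather*}
The last is a compensating functional in the sense of Kawashima \cite{Ka}.

\begin{lemma}\label{linlem}
Let $(V,g)$ solve \eqref{lin}, with $g$ microscopic. Put $\Lambda=\ga\ell^2$ and $\|r\|=\|r_1\|+\|r_2\|_-$. Then
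\begin{align}
E_0'-J&\le C\|V\|\big(\Lambda\|V\|+\Lambda\|g\|+\|r\|\big),\label{e0}\\
E_1'+J+c\|g\|_{W+}^2&\le o(1)\big(\|V_x\|^2+\|g_x\|_W^2\big)+C_\delta\|g\|_+\big(\Lambda\|g\|_++\|r\|\big),\label{e1}\\
E_2'+c\|g\|_{W+}^2&\le o(1)\|V\|^2+C_\delta\big(\|V\|+\|g\|_+\big)\big(\Lambda\|V\|+\Lambda\|g\|_++\|r\|\big),\label{e2}\\
E_3'+c\|V_x\|^2&\le C\big(\|g\|_{W+}^2+\|g_x\|_{W+}^2+\|r\|^2\big).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
First derivatives of the coefficients are $O(\Lambda)$. Let $\psi=\CK V_\rho$. Then $\frac{d}{dt}\frac12\int V_\rho\psi=\int\psi V_{\rho,t}+O(\Lambda\|V\|^2)$, and $V_{\rho,t}=-u_1V_{\rho,x}-\rho V_{u_1,x}+O(r_1)$. Integration by parts gives
\[
-\int\psi u_1V_{\rho,x}=\int(u_1\psi)_x(-\psi_{xx}+\rho_e'\psi)=O(\Lambda\|V\|^2).
\]
Since $\psi_x=\CK V_{\rho,x}-\CK(\rho_e''\phi_x\psi)$, we conclude that
\begin{equation}\label{field}
\frac d{dt}\frac12\int V_\rho\CK V_\rho=\int\rho V_{u_1}\CK V_{\rho,x}+O\big(\Lambda\|V\|^2+\|V\|\|r_1\|\big).
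\end{equation}
Multiply the first equation of \eqref{lin} by $A_0V$. The field term cancels with \eqref{field}, and \eqref{e0} follows.

Multiply the second equation by $\ta Wg$. By \eqref{W1}, the terms $\xi_1g_x$ and $\phi_xg_{\xi_1}$ and the time derivative of $\ta W$ contribute at most $C_\delta\Lambda\|g\|_+^2$. By \eqref{W3} and \eqref{dual}, $\CC V_x$ contributes $J+o(1)\|V_x\|\|g\|_{W+}$. Next, $\FP_0(\xi_1g_x)=M\pi$ with $\pi$ a collision invariant of size $O(|g_x|_W)$. As $\int g\pi\,d\xi=0$, \eqref{W3} shows that it contributes $o(1)\|g_x\|_W\|g\|_{W+}$. With \eqref{W2}, this gives \eqref{e1}.

The function $f=M'V+g$ solves
\[
f_t+\xi_1f_x-\phi_xf_{\xi_1}+M'\e\,\CK V_{\rho,x}-Lg=M'r_1+r_2+\big[(\pa_t+\xi_1\pa_x-\phi_x\pa_{\xi_1})M'\big]V .
\]
Multiply it by $\ta Wf$. By \eqref{W2} and \eqref{W3},
\[
-\int fW\,Lg\,d\xi\ge c|g|_{W+}^2-o(1)|V|^2,\qquad\ta\int fW\,M'\e\,d\xi=\rho V_{u_1}+o(1)\big(|V|+|g|_{W+}\big).
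\]
Since $\|\CK V_{\rho,x}\|\lesssim\|V\|$, adding \eqref{field} gives \eqref{e2}.

Finally, differentiate $J$ in the form \eqref{dual}. In the term with $V_{xt}$, integrate by parts in $x$ and use $\|V_t\|\lesssim\|V_x\|+\|g_x\|_W+\|r_1\|$. In the term with $g_t$, use \eqref{lin}; only moments of $g$, $g_x$, $Lg$ and $r_2$ occur. With $Y=\|g\|_{W+}+\|g_x\|_{W+}+\|r\|$ we obtain
\[
J'+c\|(V_u,V_\ta)_x\|^2\le CY(\|V_x\|+Y).
\]
Also $\frac d{dt}\int V_{u_1}V_{\rho,x}=\int(V_{u_1,t}V_{\rho,x}-V_{u_1,x}V_{\rho,t})$. As $\CK\ge0$, this is at most $-c\|V_{\rho,x}\|^2+C\|(V_u,V_\ta)_x\|^2+CY^2$. A small $\kappa_0$ gives \eqref{e3}.
\end{proof}

At the top order we only use \eqref{e2} and the mixed derivative estimate \eqref{mixed} below. They rest on the energy identity for a transport equation with a Lipschitz field, which is justified by mollification.

\subsection{The zero-order estimate on the macroscopic part}
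For $j=0$ the term $\Lambda\|V\|^2$ in \eqref{e0} is not integrable in time. We replace $E_0$ by a weighted relative entropy. Let $\Psi(z)=z-1-\ln z$, and
\begin{gather*}
\eta_{\rm th}=\rho\bar\ta\big[\tfrac32\Psi(\ta/\bar\ta)+\Psi(\bar\rho/\rho)\big]=\tfrac32\rho\ta-\rho\bar\ta\ti s-\tfrac52\rho\bar\ta+\bar\rho\bar\ta,\qquad\Gamma=\int_{\bar\phi}^\phi(z-\bar\phi)\rho_e'(z)\,dz,\\
\eta=\tfrac12\rho|\ti u|^2+\eta_{\rm th}+\Gamma+\tfrac12\ti\phi_x^2\sim|\ti U|^2+\ti\phi^2+\ti\phi_x^2 .
\end{gather*}

\begin{lemma}\label{ent}
If $K$ is large and then $\ga$ is small, $H=\int b^2\eta\,dx$ satisfies
\[
H'+\frac\sigma\tau H-J(V^0,g^0)\lesssim\sR\sS+\frac\sigma\tau\|\ti U\|^2+\tau^{-1}\sE^{1/4}\sS^{1/2}.
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it The entropy identity.} Write $\mathcal Df=f_t+(u_1f)_x$, $\bar{\mathcal D}f=f_t+(\bar uf)_x$, $\bar D=\pa_t+\bar u\pa_x$, $p=\rho\ta$ and $\ti n=\rho_e(\phi)-\bar\rho=\ti\rho+\phi_{xx}$. Up to $O(\bar r)$, the profile satisfies $\bar D\bar\rho=-\bar\rho\bar u_x$, $\bar D\bar\ta=-\frac23\bar\ta\bar u_x$ and $\bar D\bar u=-\frac52\bar\ta_x-\bar\phi_x$. Up to terms $O((|\ti U|+|\ti\phi|)|\bar r|)$, \eqref{bal} gives
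\begin{align*}
\mathcal D(\tfrac12\rho|\ti u|^2)&=-\ti u_1p_x-\rho\ti u_1\ti\phi_x+\tfrac52\rho\ti u_1\bar\ta_x-\rho\ti u_1^2\bar u_x-\ti u\cdot\Pi[G_x],\\
\mathcal D\eta_{\rm th}&=-p\ti u_{1x}+(\ti u_1\bar p)_x-(\tfrac52+\ti s)\rho\ti u_1\bar\ta_x-\tfrac23\eta_{\rm th}\bar u_x-(\ti\ta/\ta)\,q[G_x],\\
\rho\ti u_1\ti\phi_x&=(\rho\ti u_1\ti\phi)_x+\ti\phi\,\bar{\mathcal D}\ti n-(\ti\phi\bar D\phi_x)_x+\ti\phi_x\bar D\phi_x,\\
\ti\phi\,\bar{\mathcal D}\ti n&=\bar{\mathcal D}\Gamma+\Gamma_1\bar u_x,\qquad\Gamma_1=\ti\phi\ti n-\Gamma-\bar\rho\big(\Phi'(\bar\rho)\ti n-\ti\phi\big).
\end{align*}
Adding, we find
\begin{equation}\label{id}
\eta_t+\mathfrak q_x+\mathcal Q=-\ti U\cdot A_0\CB G_x+\tfrac12\bar u_x\ti\phi_x^2-\ti\phi_x\bar D\bar\phi_x+(\ti\phi\bar D\phi_x)_x+O\big((|\ti U|+|\ti\phi|)|\bar r|\big),
\end{equation}
where
\begin{align*}
\mathfrak q&=u_1(\tfrac12\rho|\ti u|^2+\eta_{\rm th})+\bar u(\Gamma+\tfrac12\ti\phi_x^2)+\ti u_1(\ti p+\rho\ti\phi),\\
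\mathcal Q&=\bar u_x(\rho\ti u_1^2+\tfrac23\eta_{\rm th}+\Gamma_1)+\rho\ti s\ti u_1\bar\ta_x .
\end{align*}
We multiply \eqref{id} by $b^2=\om^2\bar\rho^K$ and integrate.

{\bf Step 2.} {\it The right-hand side.} The term with $\ti G_x$ gives $J(V^0,g^0)+O(\sR\sS)$, by \eqref{comm} and
\[
\||U_x|V^0\|\lesssim\|\ti U\|_{L^\infty}\|\om\ti U_x\|+\tau^{-1}\|V^0\|\lesssim\sR .
\]
By \eqref{pf} with $p=1$, \eqref{phi0} and Sobolev's inequality, the terms with $\bar G_x$ and $\bar r$ are bounded by
\[
\tau^{-1}\|\om(\ti U,\ti\phi)\|_{L^\infty}\lesssim\tau^{-1}\sE^{1/4}\sS^{1/2}+\sR\sS .
\]
Differentiating \eqref{Poi} in time gives $\ti\phi_t=\CK[\ti\rho_t+\bar\phi_{xxt}-(\rho_e'(\phi)-\rho_e'(\bar\phi))\bar\phi_t]$. Hence $\|\om(\ti\phi_x,\phi_{xx},\phi_{xt})\|\lesssim\sS$, and the three remaining terms are $O(\tau^{-1}\sS^2+\tau^{-1}\sS)=O(\sR\sS)$.

{\bf Step 3.} {\it The derivatives of $\om^2$.} Since $|\mathfrak q|\lesssim\eta$, with $y=x/\tau$ we have
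\[
(\om^2)_t\eta+(\om^2)_x\mathfrak q=\frac{2\sigma}\tau(-y^2\eta+y\mathfrak q)\le\frac\sigma\tau(C-\om^2)\eta .
\]
This produces $\frac\sigma\tau H$ on the left and $\frac{C\sigma}\tau(\|\ti U\|^2+\tau^{-5/2})$ on the right.

{\bf Step 4.} {\it The quadratic terms.} Up to $O(\sR\sS)$, it remains to bound $-\int b^2\mathcal Q^K$, where
\[
\mathcal Q^K=\mathcal Q+K\big[\bar u_x\eta-(\bar\rho_x/\bar\rho)(\mathfrak q-\bar u\eta)\big].
\]
As in Step 2, we may drop $\ti\phi_x^2$ and replace $\ti n$ by $\ti\rho$, at the cost $O(\sR\sS)$. The quadratic parts of $\eta$ and $\mathfrak q$ are then
\begin{equation}\label{diag}
\tfrac12\big(\ti U\cdot A_0\ti U+\Phi'\ti\rho^2\big)=\sum_j\eta_j\ti z_j^2\qquad\text{and}\qquad\sum_j\bar\la_j\eta_j\ti z_j^2,
\end{equation}
with $\eta_1=\eta_3=\bar\rho/4$, $\eta_4=\eta_5=\bar\rho/2$ and $\eta_2=\frac13\bar\rho\bar\ta(1-2\bar\ta/3\cs^2)>0$. Also
\[
\bar u_x=\frac{\bar z_{1,x}+\bar z_{3,x}}2,\qquad\frac{\bar\rho_x}{\bar\rho}=\frac{3\bar\ta_x}{2\bar\ta}=\frac{\bar z_{3,x}-\bar z_{1,x}}{2\cs}.
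\]
Therefore
\[
\mathcal Q^K=\sum_{i=1,3}\bar z_{i,x}\Big\{\mathcal Q_i(\ti Z)+\frac K{2\cs}\sum_j|\bar\la_j-\bar\la_i|\eta_j\ti z_j^2+O(K|\ti Z|^3)\Big\},
\]
where the $\mathcal Q_i$ are quadratic forms independent of $K$. The inner sum controls every $\ti z_j$ with $j\ne i$. When these vanish, we have $\ti s=0$, $\ti u_1^2=\cs^2\ti\rho^2/\bar\rho^2$ and $\Gamma_1=\frac12(\rho\Phi')'\ti\rho^2$ to leading order. Then
\[
2\mathcal Q_i=\Big(\frac{\cs^2}{\bar\rho}+\frac{5\bar\ta}{9\bar\rho}+\frac12(\rho\Phi')'\Big)\ti\rho^2=\frac{\cs}{\bar\rho}(\rho\cs)'\,\ti\rho^2,
\]
which is positive by $(\mathcal R)$. So for large $K$ the quadratic form in braces is positive definite. For small $\ga$ it follows that $\mathcal Q^K\ge0$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
For $0\le j\le N-1$ put
\[
\CE_j=E_0(V^j)+E_1(g^j)+E_2(V^{j+1},g^{j+1})+\kappa_1E_3(V^j,g^j),
\]
with $E_0(V^0)$ replaced by $H$. When we add the estimates, the terms $J$ cancel. We first choose $\kappa_1$ small. Then $E_3$ is dominated by the other terms of $\CE_j$, and the terms with $g$ in \eqref{e3} are absorbed. We then fix $\delta$ so small that the terms $o(1)$ are absorbed. By Lemma \ref{fac} and \eqref{comm}, all other errors in Lemma \ref{linlem} are $O(\ell^{2j}\sR\sS)$. For instance, for $j\ge1$ the right side of \eqref{e0} is $O(\ell^{j-1}\sS\cdot\ell^{j+1}\sR)$. Thus, for $j\ge1$,
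\[
\CE_j'+c\big(\|V^{j+1}\|^2+\|g^j\|_+^2+\|g^{j+1}\|_+^2\big)\lesssim\ell^{2j}\sR\sS .
\]
For $j=0$ the same holds, with the additional terms of Lemma \ref{ent}.

For $|\beta|\ge1$ and $j+|\beta|\le N$, the function $h=\pa_\xi^\beta g^j$ is microscopic, and solves
\[
h_t+\xi_1h_x-\phi_xh_{\xi_1}-Lh=\pa_\xi^\beta\big[\FP_0(\xi_1g^j_x)-\CC V^j_x+r_2\big]-[\pa_\xi^\beta,\xi_1]g_x^j+[\pa_\xi^\beta,L]g^j .
\]
Multiply by $\ta Wh$, and use \eqref{W2} and \eqref{bil}. This gives
\begin{equation}\label{mixed}
E_1(h)'+c\|h\|_+^2\lesssim\|V^{j+1}\|^2+\sum_{|\beta'|<|\beta|}\big(\|\pa_\xi^{\beta'}g^j\|_+^2+\|\pa_\xi^{\beta'}g^{j+1}\|_+^2\big)+\ell^{2j}\sR\sS .
\end{equation}
For a small $\kappa_2$ we define
\[
\CE=\sum_{j\le N-1}\ell^{-2j}\Big(\CE_j+\sum_{1\le|\beta|\le N-j}\kappa_2^{|\beta|}E_1(\pa_\xi^\beta g^j)\Big).
\]
The comparison with $\sE$ follows from \eqref{phi0}. Since $\tau^{-1}\le\ga^2\ell^2$, both $\tau^{-1}|\CE-H|$ and the terms from differentiating $\ell^{-2j}$ are $O(\sR\sS)$. Hence
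\[
\CE'+\frac\sigma\tau\CE+c\sD\lesssim\sR\sS+\frac\sigma\tau\|\ti U\|^2+\tau^{-1}\sE^{1/4}\sS^{1/2}.
\]
For small $\ga$, Young's inequality gives \eqref{energy}.\qed

\section{Local existence}

\begin{lemma}\label{loc}
Let $N\in\{2,5\}$ and $f=F-M_{\bar U}$. There are $\ga_1,t_1>0$ with the following property. If $T\ge1/\ga_1$, $F(t_0)\ge0$ and $\|f(t_0)\|_{H^N_w}\le\ga_1$, then \eqref{VPB} has a unique solution on $[t_0,t_0+t_1]$ with $f\in C_tH^N_w$ and $\lr\xi^{1/2}f\in L^2_tH^N_w$, and $F\ge0$. If $\lr xf(t_0)\in H^N_w$, then $\lr xf$ lies in the same spaces.
\end{lemma}

\begin{proof}
As in \cite{Guo}, we start from $F^0=M_{\bar U}$ and iterate
\[
(\pa_t+\xi_1\pa_x-\phi^n_x\pa_{\xi_1})F^{n+1}+Q^-(F^n,F^{n+1})=Q^+(F^n,F^n).
\]
The scheme preserves positivity. The potential $\phi^n$ is obtained from \eqref{Poi} by the contraction principle, and is unique by the maximum principle. It satisfies $\|\ti\phi^n\|_{H^{N+2}}\lesssim\|f^n\|_{H^N_w}+T^{-1}$. With $\bar M=M_{\bar U}$ and its collision frequency $\nu$,
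\begin{align*}
(\pa_t+\xi_1\pa_x-\phi_x^n\pa_{\xi_1}+\nu)f^{n+1}={}&2Q^+(\bar M,f^n)-Q^-(f^n,\bar M)+Q^+(f^n,f^n)\\
&-Q^-(f^n,f^{n+1})-(\pa_t+\xi_1\pa_x-\phi^n_x\pa_{\xi_1})\bar M .
\end{align*}
Give the derivatives of order $i$ the weight $\varsigma^i$, with $\varsigma$ small. Let $X_n$ be the resulting squared $H^N_w$ norm of $f^n$, and $Y_n$ the same norm with an extra factor $\nu$. By \eqref{bil}, the commutators with the collision terms are $O(\varsigma)(Y_n+Y_{n+1})$. The quadratic terms are $O(X_n^{1/2}+X_{n+1}^{1/2})(Y_n+Y_{n+1})$. So, as long as $X_n$ and $X_{n+1}$ are small, \eqref{Schur} gives
\[
X_{n+1}'+(2-\vartheta_1')Y_{n+1}\le\vartheta_2'Y_n+C(X_n+X_{n+1}+T^{-1}),\qquad\vartheta_1'+\vartheta_2'<2 .
\]
For small $t_1$, induction yields $\sup X_n+\int Y_n\,dt\lesssim\ga_1$. The same estimate for differences, without derivatives, gives convergence and uniqueness. Continuity in time follows from the transport equation. Multiplication by $\lr x$ commutes with $Q$, and its commutator with $\xi_1\pa_x$ is $O(\lr\xi/\lr x)$ relative to $\lr x$, which is small if we use $\lr{\varsigma x}$ instead. So the estimate, which is now linear in the weighted norm, also applies to $\lr{\varsigma x}f^n$.
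\end{proof}

\section{Global existence and large time behavior}

\begin{proof}[Proof of Theorem \ref{thm1}]
We use setting (I) with $T=1/\eps$. The quantities $\sE^{1/2}$ and $\|F-M_{\bar U}\|_{H^2_w}$ are comparable up to $O(\tau^{-1/2})$. By Lemma \ref{prof}$(iii)$, $\sE(0)\lesssim\|F_0-M_{U^r(0)}\|^2_{H^2_w}+\eps$. As long as \eqref{aps} holds, integrating \eqref{energy} gives
\[
\sup\sE+\int\sD\,dt\lesssim\sE(0)+\eps^{1/3}\sup\sE^{1/3}+\eps^{1/2},\qquad\text{hence}\qquad\sup\sE+\int\sD\,dt\lesssim\sE(0)+\eps^{1/2}.
\]
For small $\eps_0$ this improves \eqref{aps}, so Lemma \ref{loc} continues the solution for all time. The bound \eqref{stab} follows from \eqref{phi0} and Lemma \ref{prof}$(iii)$.

Let $y=\|\ti U_x\|^2+E_1(g^0)$. Then $y\lesssim\sD$. By \eqref{lin} and \eqref{e1}, $y'\lesssim\sS^2$. Both $\sD$ and $\sS^2$ are integrable, so $y(t)\to0$. Since $\|\ti U\|$ and $\|\ti G_x\|$ are bounded, Sobolev's inequality shows that $\ti U$ and $|\ti G|$ tend to zero uniformly. By \eqref{Poi} and the maximum principle,
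\begin{equation}\label{phip}
\|\ti\phi\|_{L^p}\lesssim\|\ti\rho\|_{L^p}+\|\bar\phi_{xx}\|_{L^p},\qquad1\le p\le\infty .
\end{equation}
With $|\bar G|\lesssim\tau^{-1}$ and Lemma \ref{prof}$(iii)$, this proves \eqref{conv}.
\end{proof}

\section{The sharp decay rate}

We now prove Theorem \ref{thm2}, using setting (II). The constant $T$ will be large. Given $T$, we take $\eps_1$ so small that $T\le1/\eps$ and $\sE(0)\le T^{-1}$. This is possible by Lemma \ref{prof}$(iii)$, because $\bar G(0)=0$. Put
\[
m(t)=\|\ti U(t)\|_{L^1},\qquad I_t=\{t'\in[0,t]:t'+T\ge\tau/2\}.
\]
Since $\|f\|_{L^1}\lesssim\tau^{1/2}\|\om f\|$, the function $m$ is continuous and $m(0)\lesssim1$. We work on the maximal time interval on which
\begin{equation}\label{boot}
\sE\le\ga^2\ell,\qquad m\le\tau^{\kappa/4}.
\end{equation}

\subsection{Reduction to an $L^1$ bound}
Nash's inequality $\|\ti U\|^2\lesssim m^{4/3}\sD^{1/3}$ and Young's inequality turn \eqref{energy} into
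\[
\CE'+\frac3{4\tau}\CE+c\sD\lesssim(1+m^2)\tau^{-3/2}.
\]
Multiply by $\tau^{3/4}$ and integrate. If $1+m\lesssim\mathsf L$ with $\mathsf L(t)$ nondecreasing, we obtain
\begin{equation}\label{Nash}
\sE(t)+\int_{I_t}\sD\,dt'\lesssim\mathsf L(t)^2\tau^{-1/2}.
\end{equation}
With $\mathsf L=\tau^{\kappa/4}$ the right side is $\tau^{-\kappa/2}\ell$. For large $T$ this improves the first bound in \eqref{boot}. It also gives $\int_{I_t}\sS\,dt'\lesssim\tau^{1/2}\ell^{1/2}$.

\subsection{Diagonalization}
Let $\CN$ be the class of functions $f$ such that, for all $t$ in our interval,
\[
\int_{I_t}\big(\|f\|_{L^1}+\tau^{1/2}\|f\|_{L^\infty}\big)dt'\lesssim1 .
\]
We write $f\equiv f'$ if $f-f'\in\CN$. By \eqref{pf}, products of profile factors of total order at least two are in $\CN$. So is every $f$ with
\begin{equation}\label{neg}
\|\om f\|+\|f\|_{L^\infty}\lesssim\ell^2\sS,
\end{equation}
because $\tau\ell^{5/2}\le1$. Give each factor of order $i$ the \emph{degree} $i+1$. In the products below, all fluid and kinetic factors have order at most four, and at most one is not low. Bounded multiples of the following are in $\CN$.
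\begin{itemize}
\item Products of degree at least four that contain a derivative. If a fluid or kinetic factor has order $i\ge1$, the highest one is $O(\ell^{i-1}\sS)$ in both norms of \eqref{neg}, and \eqref{f1} applies to the others. If only profile factors carry derivatives, use \eqref{pf} and $\tau^{-1}\le\ell^{1/2}\tau^{-3/4}$.
\item $|\ti G_{xx}|_+$, by \eqref{f3}.
\item $|r_2^1|_-$, by \eqref{rem}; note that $\pa r_2^1$ consists of terms of the same types as $r_2^2$.
\end{itemize}

Let $\mathsf B=-\CB L^{-1}\CC$, and let $\mathsf d=dZ\,\mathsf B\,(dZ)^{-1}$ be its matrix in the coordinates $Z$, evaluated at $\bar U$. By \eqref{dual}, $A_0\mathsf B$ is the matrix of the form $-\ta\int\CC V\,L^{-1}\CC V'/M$. The images under $\CC$ of the four coordinate vectors of $(u,\ta)$ have different parities in $\xi-u$, and $L$ commutes with reflections about $u$. So $\mathsf B$ is diagonal, with a zero entry for $\rho$ and four positive entries.

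Write $i\sim j$ if $\la_i$ and $\la_j$ are the same function. Then $\mathsf d_{ij}=0$ if $i\sim j$ and $i\ne j$. By \eqref{diag}, $2\eta_i\mathsf d_{ii}=R_i\cdot A_0\mathsf BR_i$, where $R_i=\pa U/\pa z_i$. Every $R_i$ has a nonzero $(u,\ta)$ component, so $\mathsf d_{ii}\ge c$. With $\mathcal Y=dZ\,\CB L^{-1}$, evaluated at $U$, define
\begin{equation}\label{v}
v_i=\ti z_i+(\mathcal Y\ti G_x)_i+\sum_{j\not\sim i}\frac{\mathsf d_{ij}}{\bar\la_j-\bar\la_i}\ti z_{j,x}.
\end{equation}
By \eqref{f1}, for $j\le2$,
\begin{equation}\label{vb}
\|v-\ti Z\|_{L^1}\lesssim\tau^{1/2}\ell^{3/2}\le1,\quad\|v-\ti Z\|_{L^\infty}\lesssim\ell^2,\quad\|\pa^jv\|\lesssim\ell^{j+1/2},\quad\|\pa^jv\|_{L^\infty}\lesssim\ell^{j+1}.
\end{equation}

\begin{lemma}\label{dia}
Put $\la_{ij}=\pa\la_i/\pa z_j$ and $\la_i^\sharp=\bar\la_i+\frac12\la_{ii}v_i$, with all coefficients evaluated at $\bar Z$. Then
\begin{equation}\label{veq}
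v_{i,t}+(\la_i^\sharp v_i)_x-(\mathsf d_{ii}v_{i,x})_x\equiv\mathcal L_i+\mathcal T_i,
\end{equation}
where the following sums run over $j\in\{1,3\}$:
\[
\mathcal L_i=\sum_{j\ne i}\la_{ij}(v_i\bar z_{j,x}-v_j\bar z_{i,x})-v_2\sum_j\mathsf a_{ij}\bar z_{j,x},\qquad
\mathcal T_i=-\sum_{j\ne i}\la_{ij}v_jv_{i,x}-v_2\sum_j\mathsf a_{ij}v_{j,x}.
\]
\end{lemma}

\begin{proof}
Multiply \eqref{mac} by $dZ$, use \eqref{Euler}, and subtract the equation of the profile. This gives
\begin{equation}\label{zeq}
\ti z_{i,t}+\la_i(Z)\ti z_{i,x}+(\la_i(Z)-\bar\la_i)\bar z_{i,x}+\ti z_2\sum_{j=1,3}\mathsf a_{ij}(Z)z_{j,x}=-(dZ\,\CB\ti G_x)_i+n_i .
\end{equation}
Here $n$ is a combination of $\bar r$, $\CB\bar G_x$ and $(\phi-\Phi(\rho))_x$. Now $\phi-\Phi(\rho)$ is $\phi_{xx}$ times a smooth function of $(\rho,\phi)$. So $n$ and $n_x$ are in $\CN$. Differentiating \eqref{zeq} shows that $(\pa_t+\bar\la_j\pa)\ti z_{j,x}\equiv0$. Therefore
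\begin{equation}\label{nf}
(\pa_t+\bar\la_i\pa)\Big(\frac{\mathsf d_{ij}}{\bar\la_j-\bar\la_i}\ti z_{j,x}\Big)\equiv-\mathsf d_{ij}\ti z_{j,xx},\qquad j\not\sim i .
\end{equation}
Next, apply $\mathcal Y$ to the second equation of \eqref{lin} with $j=1$. By Lemma \ref{corr}, $\mathcal Y$ is bounded for the norm $|\cdot|_-$. The terms $\FP_1(\xi_1\ti G_{xx})$, $\phi_x\ti G_{x\xi_1}$ and $r_2^1$ give elements of $\CN$, and so does $\bar\la_i(\mathcal Y\ti G_x)_x$. Hence
\[
(dZ\,\CB\ti G_x)_i\equiv(\pa_t+\bar\la_i\pa)(\mathcal Y\ti G_x)_i-\sum_j\mathsf d_{ij}\ti z_{j,xx}.
\]
Insert this in \eqref{zeq} and add \eqref{nf}. Expanding the coefficients at $\bar Z$, and replacing $\ti z$ by $v$ in the remaining terms, creates only errors in $\CN$. We obtain
\[
v_{i,t}+\bar\la_iv_{i,x}-\mathsf d_{ii}v_{i,xx}\equiv-\sum_{j=1,3}\big[\la_{ij}v_j(v_i+\bar z_i)_x+\mathsf a_{ij}v_2(v_j+\bar z_j)_x\big].
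\]
Adding $\bar\la_{i,x}v_i=\sum_j\la_{ij}\bar z_{j,x}v_i$ to both sides gives \eqref{veq}.
\end{proof}

\subsection{The $L^1$ estimate}
Let $f_i$ denote the left side of \eqref{veq}. In the sense of distributions,
\begin{equation}\label{Kato}
|v_i|_t+(\la_i^\sharp|v_i|)_x-(\mathsf d_{ii}|v_i|_x)_x\le|f_i| .
\end{equation}

\begin{lemma}\label{trans}
If $j\not\sim k$, then $v_jv_{k,x}\in\CN$. In particular $\mathcal T_i\in\CN$.
\end{lemma}

\begin{proof}
Fix $t$, and let $h=\tau^{1/4}$, $\Theta(x)=e^{-|x|/h}/2h$ and $\Xi(x)=\int_{-\infty}^x\Theta$. Put $\mathcal J=\iint\Theta(y-x)|v_j(x)||v_k(y)|\,dxdy$, which is symmetric in $j,k$. To estimate it, we may suppose that $\bar\la_j-\bar\la_k\ge c$. By \eqref{boot} and \eqref{vb},
\[
\|v\|_{L^1}\lesssim\tau^{\kappa/4},\qquad\int_{I_t}\|f\|_{L^1}dt'\lesssim\tau^{\kappa/4}+\tau\ell^2\lesssim\tau^{2\kappa}.
\]
We have $\la_k^\sharp(y)-\la_j^\sharp(x)\le-c+C\ell+C|x-y|/\tau$, $|\Theta'|\le\Theta/h$ and $|x|\Theta\le1$. So, for large $T$, \eqref{Kato} gives on $I_t$
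\[
\frac d{dt'}\iint\Xi(y-x)|v_j(x)||v_k(y)|\,dxdy+c\mathcal J\lesssim\tau^{-1}\|v\|_{L^1}^2+\|v\|_{L^1}\|f\|_{L^1}.
\]
Thus $\int_{I_t}\mathcal J\,dt'\lesssim\tau^{3\kappa}$. Since $\Theta$ is the Green function of $1-h^2\pa^2$, we have
\[
|v_{k,x}|\le h^{-1}\Theta*|v_k|+h\,\Theta*|v_{k,xx}| .
\]
Together with \eqref{vb}, this gives
\[
\int_{I_t}\|v_jv_{k,x}\|_{L^1}dt'\lesssim h^{-1}\tau^{3\kappa}+h\tau\ell^3\lesssim\tau^{-1/4+3\kappa}.
\]
Finally, $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^1}\|g_x\|_{L^\infty}$ for any $g$, and $\|(v_jv_{k,x})_x\|_{L^\infty}\lesssim\ell^4$. Therefore
\[
\int_{I_t}\|v_jv_{k,x}\|_{L^\infty}dt'\lesssim\ell^2\tau^{1/2}\tau^{-1/8+3\kappa/2}\le\tau^{-1/2},
\]
because $\kappa\le1/28$.
\end{proof}

The terms $\mathcal L_i$ are not small for strong waves. We absorb them with the weights
\[
a_1=e^{K_1(\bar z_3-z_3(U_-))},\qquad a_3=e^{K_1(z_1(U_+)-\bar z_1)},\qquad a_2=a_4=a_5=a_1a_3 .
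\]
All are at least one. By Lemma \ref{prof}$(i)$, $a_i=1$ on the support of $\bar z_{i,x}$ for $i=1,3$. Since $(\pa_t+\bar\la_i\pa)\bar z_j=(\bar\la_i-\bar\la_j)\bar z_{j,x}+O(\bar r)$, we have
\[
(\pa_t+\bar\la_i\pa)a_i\le-cK_1a_i\sum_{j\in\{1,3\},\,j\ne i}\bar z_{j,x}+O(K_1a_i|\bar r|),
\]
with $c$ independent of $K_1$. The sum $\sum_ia_i|\mathcal L_i|$ has three kinds of terms, in each of which $j\in\{1,3\}$:
\begin{itemize}
\item $a_i\bar z_{j,x}|v_i|$ with $j\ne i$;
\item $a_i\bar z_{i,x}|v_j|\le a_j\bar z_{i,x}|v_j|$ with $\{i,j\}=\{1,3\}$;
\item $a_i\bar z_{j,x}|v_2|\le a_2\bar z_{j,x}|v_2|$.
\end{itemize}
For a large fixed $K_1$, all three are dominated by $-\sum_i|v_i|(\pa_t+\bar\la_i\pa)a_i$, up to $O(|\bar r||v|)$. Multiply \eqref{Kato} by $a_i$, integrate and sum. By Lemma \ref{trans}, for some $n\in\CN$,
\[
\frac d{dt}\sum_i\int a_i|v_i|\,dx\lesssim\|n\|_{L^1}+\int\big(|\bar U_x||v|+|\bar U_x|^2+|\bar U_{xx}|+|\bar r|\big)|v|\,dx\lesssim\|n\|_{L^1}+\tau^{-1}\ell .
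\]
The interval $[0,t]$ is covered by $O(\log\tau)$ intervals $I_{t'}$. Hence $m\lesssim\log\tau$.

For large $T$, this improves the second bound in \eqref{boot}. By Lemma \ref{loc}, \eqref{boot} therefore holds for all time. By uniqueness, the solution is that of Theorem \ref{thm1}. Using \eqref{Nash} again, we have proved
\begin{equation}\label{L1}
m(t)\lesssim\log\tau,\qquad\sE(t)+\int_{I_t}\sD\,dt'\lesssim\tau^{-1/2}\log^2\tau .
\end{equation}

\subsection{The upper bound}
By Lemmas \ref{dia} and \ref{trans},
\[
v_{i,t}+(\bar\la_i+\la_{ii}v_i)v_{i,x}-(\mathsf d_{ii}v_{i,x})_x\equiv O(\tau^{-1}|v|).
\]
The maximum principle and Gronwall's inequality give $\|v(t)\|_{L^\infty}\lesssim\|v(t')\|_{L^\infty}+\tau^{-1/2}$ for every $t'\in I_t$. Let $t\ge T$, so that $|I_t|=\tau/2$. By \eqref{L1},
\[
\int_{I_t}\|\ti U\|_{L^\infty}^4dt'\lesssim\sup_{I_t}\sE\int_{I_t}\sD\,dt'\lesssim\tau^{-1}\log^4\tau .
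\]
So $\|\ti U(t')\|_{L^\infty}\lesssim\tau^{-1/2}\log\tau$ for some $t'\in I_t$. By \eqref{vb}, the same bound holds at time $t$. Interpolation with \eqref{L1} gives $\|\ti U\|_{L^p}\lesssim\tau^{-\frac12(1-\frac1p)}\log\tau$.

For the microscopic part, \eqref{e1}, \eqref{f1} and \eqref{rem} give
\[
E_1(g^0)'+cE_1(g^0)\lesssim\ell^3+\ell^2\sD .
\]
Since $\int_{I_t}\sD\lesssim\ell$, it follows that $\|\om\ti G\|\lesssim\ell^{3/2}$ for $t\ge T$. As $\|\ti G_x\|\lesssim\ell^{3/2}$ too, $|\ti G|$ is $O(1)$ in $L^1$ and $O(\tau^{-1/2})$ in $L^\infty$. The same is true of $|\bar G|$. With Lemma \ref{prof}$(iii)$ and \eqref{phip}, this proves the upper bounds in Theorem \ref{thm2} for $t\ge t_*(\eps)$.

\subsection{The lower bound}
By \eqref{bal}, the entropy satisfies
\begin{equation}\label{seq}
(\rho\ti s)_t+\big(\rho u_1\ti s+q[G]/\ta\big)_x=\Sigma:=-\int\frac{G\,\CC U_x}M\,d\xi .
\end{equation}
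Insert $G=\bar G+\ti G$. By Lemma \ref{corr} and the positivity of $\mathsf B$,
\[
\Sigma\ge c\bar u_x^2-C\Sigma_1,\qquad\Sigma_1=(e^{-ct}+|\ti U|)|\bar U_x|^2+|\ti U_x||\bar U_x|+|\ti G||U_x| .
\]
We have $\|\Sigma_1\|_{L^1}\lesssim e^{-ct}+\tau^{-1}\ell+\tau^{-1/2}\ell^{3/2}+\ell\sD^{1/2}$. By \eqref{L1}, this is integrable on $[0,\infty)$.

Let $y(t,x)$ be the mass coordinate, defined by $y_x=\rho$, $y_t=-\rho u_1$ and $y(0,0)=0$. Take $\psi\in C_c^\infty(\R)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. For $t_2\ge\eps^{-2}$ and a large constant $K_2$, put $X=K_2\sqrt{t_2}$. Testing \eqref{seq} with $\psi(y/X)$ gives
\begin{equation}\label{test}
\int\rho\ti s\,\psi\,dx\Big|_{t=t_2}\ge c\int_0^{t_2}\!\!\int\bar u_x^2\psi\,dxdt-\frac CX\int_0^{t_2}\!\!\int\big(|\bar U_x|+|\ti G|\big)|\psi'|\,dxdt-C,
\end{equation}
with $c$ and $C$ independent of $K_2$. We estimate the three integrals on the right.

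Since $U_-\ne U_+$, the integral of $\bar u_x$ over $|x|\le C(t+1/\eps)$ is at least $c$. For $t\le\sqrt{t_2}$ and large $K_2$, we have $\psi=1$ on this set, because $|y|\lesssim|x|+t$. By the Cauchy-Schwarz inequality,
\[
\int_0^{t_2}\!\!\int\bar u_x^2\psi\,dxdt\ge c\int_0^{\sqrt{t_2}}\frac{dt}{t+1/\eps}\ge c\log(\eps\sqrt{t_2}).
\]
Summing \eqref{L1} over dyadic intervals, we get
\[
\frac1X\int_0^{t_2}\!\!\int|\ti G||\psi'|\,dxdt\lesssim X^{-1/2}\int_0^{t_2}\sD^{1/2}dt\lesssim K_2^{-1/2}\log t_2 .
\]
For the last integral, let $\psi_1$ be a bounded primitive of $|\psi'|$. For $i=1,3$,
\[
\frac d{dt}\int\bar z_{i,x}\psi_1(y/X)\,dx=\frac1X\int\rho\big[(\bar\la_i-u_1)\bar z_{i,x}+O(\bar r)\big]|\psi'|\,dx .
\]
The integral on the left is bounded, and $\bar\la_i-u_1$ has a fixed sign and modulus at least $c$. So
\[
\frac1X\int_0^{t_2}\!\!\int|\bar U_x||\psi'|\,dxdt\lesssim1+X^{-1}\log t_2\lesssim1 .
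\]

Fix $K_2$ large. For $t_2\ge t_*(\eps)$, the right side of \eqref{test} is then at least $c\log t_2$. The function $x\mapsto\psi(y/X)$ is supported in an interval of length $O(\sqrt{t_2})$. H\"older's inequality gives
\[
\|\ti s(t_2)\|_{L^p}\ge c\,t_2^{-\frac12(1-\frac1p)}\log t_2 .
\]
The entropy of $U^R$ is $\bar s$, so $|\ti s|\lesssim|U-U^R|\lesssim|F-M_{U^R}|$. This proves the lower bound in \eqref{rate}, and completes the proof of Theorem \ref{thm2}.\qed

\section{Appendix}

We use three classical facts on hard spheres; see \cite{CIP,Guo}. The gain term is symmetric, and has Carleman's representation
\[
Q^+(f,g)(\xi)=\int\frac{g(\xi')}{|\xi-\xi'|}\int_{E}f\,dE\,d\xi',
\]
where $E$ is the plane through $\xi$ orthogonal to $\xi-\xi'$. The collision frequency $\nu=\pi\int|\xi-\xi_*|M(\xi_*)d\xi_*$ is comparable to $\lr\xi$, and $\nu/|\xi|\to\pi\rho$ as $|\xi|\to\infty$. Finally, if $h_0$ is the projection of $h$ in $L^2(Md\xi)$ onto the collision invariants, then
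\begin{equation}\label{gap}
-\int h\,L(Mh)\,d\xi\ge c\int\lr\xi M|h-h_0|^2d\xi .
\end{equation}
The next lemma is essentially known (cf.\ \cite{GMM}); we prove the form that we need.

\begin{lemma}\label{col}
Let $w$ be admissible, and let $(\cdot,\cdot)_w$ be the inner product of $L^2_w$. There are $\vartheta_1,\vartheta_2>0$ with $\vartheta_1+\vartheta_2<2$, and a ball $B\subset\R^3$, such that
\begin{gather}
|Q^\pm(f,g)|_-\lesssim|f|_+|g|+|f||g|_+,\label{bil}\\
2\big|(Lf+\nu f,g)_w\big|\le\vartheta_1|\nu^{1/2}g|^2+\vartheta_2|\nu^{1/2}f|^2+C\int_B(f^2+g^2)\,d\xi,\label{Schur}\\
-(Lg,g)_w\ge c|g|_+^2-C\int_Bg^2d\xi .\label{Gard}
\end{gather}
\end{lemma}

\begin{proof}
We claim that $Q^+(w^{-2},w^{-2})\lesssim\lr\xi w^{-2}$. For a Gaussian weight, the gain term equals the loss term. For $w=\lr\xi^k$, symmetry lets us restrict to $|\xi_*'|\ge|\xi|/\sqrt2$. The integral over $E$ is then $O(\lr\xi^{2-2k})$, and the integral in $\xi'$ is $O(\lr\xi^{-1})$. This proves the claim. By the Cauchy-Schwarz inequality,
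\[
Q^+(f,g)^2\lesssim\lr\xi w^{-2}\,Q^+(w^2f^2,w^2g^2).
\]
Integration in $\xi$ gives \eqref{bil} for $Q^+$. The bound for $Q^-$ is immediate.

We have $Lf+\nu f=2Q^+(M,f)-Q^-(f,M)$. The second term contributes $O(|g|\int\lr\xi|f|\,d\xi)$. This is at most $\varsigma(|f|^2+|g|^2)+C_\varsigma\int_B f^2$ for any $\varsigma>0$ and a large ball $B$. The first term has the kernel
\[
\mathbf k(\xi,\xi')=\frac{2\rho}{\sqrt{2\pi\ta}}\,\frac{e^{-\zeta^2/2\ta}}r,\qquad\xi'=\xi-rn,\quad r=|\xi-\xi'|,\quad\zeta=(\xi-u)\cdot n .
\]
Let $S_1(\xi)$ and $S_2(\xi')$ be the integrals of $\mathbf k(\xi,\xi')w(\xi)/w(\xi')$ in $\xi'$ and in $\xi$, respectively. They are locally bounded. By Schur's test, it suffices to show that the upper limits of $S_1/\nu$ and $S_2/\nu$ at infinity add up to less than two.

For the Gaussian weight,
\[
\frac{w(\xi)}{w(\xi')}\le\exp\Big(\frac{2r\zeta-r^2}{4\ta_*}+Cr\Big).
\]
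The form $\zeta^2/2\ta-(2r\zeta-r^2)/4\ta_*$ is positive definite, since $\ta<2\ta_*$. So $S_1$ and $S_2$ are bounded.

Let $w=\lr\xi^k$. In $S_1$ substitute $r=|\xi|y$, and use $\xi\cdot n$ as a coordinate on the sphere. The region $|\xi\cdot n|>|\xi|/2$ is exponentially small. Elsewhere $|\xi'|^2\ge|\xi|^2(1+y^2)/2$, and dominated convergence gives
\[
\frac{S_1(\xi)}{|\xi|}\to4\pi\rho\int_0^\infty\frac{y\,dy}{(1+y^2)^{k/2}}=\frac{4\pi\rho}{k-2}.
\]
The weak form of $Q^+$ gives
\[
\frac{S_2(\xi')}{|\xi'|}=\iint_{\R^3\times\mathbb S^2}\frac{|\xi'-\xi_*|M(\xi_*)}{2|\xi'|\,w(\xi')}\,w\Big(\frac{\xi'+\xi_*+|\xi'-\xi_*|n}2\Big)\,dn\,d\xi_*\to\frac\rho2\int_{\mathbb S^2}\Big|\frac{e_1+n}2\Big|^kdn=\frac{4\pi\rho}{k+2}.
\]
Both limits are uniform in $U$, and $\frac4{k-2}+\frac4{k+2}\le\frac32$. This proves \eqref{Schur}. Taking $f=g$ gives \eqref{Gard}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{wt}]
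Let $w_0=\lr\xi^6$ and $\mu=M+\delta w_0^{-2}$. The bounds \eqref{W1} follow from $\delta w_0^{-2}\le\mu\lesssim w_0^{-2}$, $M\le\mu$ and $w_0\lesssim w$.

Put $h=g/\mu$, so that $g=Mh+\delta w_0^{-2}h$. As $g$ is microscopic, $\int Mh\psi=-\delta\int w_0^{-2}h\psi$ for every collision invariant $\psi$. Hence the coefficients of $h_0$ are $O(\delta^{1/2})(\int\mu h^2)^{1/2}$. Apply \eqref{gap} to $Mh$, and \eqref{Gard} with the weight $w_0$ to $w_0^{-2}h$. This gives
\begin{align*}
-\int\frac{g\,Lg}\mu&=-\int h\,L(Mh)-\delta\big(L(w_0^{-2}h),w_0^{-2}h\big)_{w_0}\\
&\ge c\int\lr\xi M|h-h_0|^2+c\delta\int\lr\xi w_0^{-2}h^2-C\delta\int_Bh^2\ \ge\ (c-C\delta)\int\lr\xi\frac{g^2}\mu .
\end{align*}
Adding $\delta$ times \eqref{Gard} with the weight $w$ gives \eqref{W2} for small $\delta$.

Finally, $MW-1=-\delta w_0^{-2}/\mu+\delta Mw^2$. The quotient is at most one, and tends to zero pointwise as $\delta\to0$. Since $\lr\xi^{7/2}w_0^{-1}\in L^2$, dominated convergence gives, for any $f$,
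\[
\Big|\int f\pi(MW-1)\,d\xi\Big|\le o(1)\|\lr\xi^{-1/2}w_0f\|_{L^2_\xi}+C\delta|f|_- .
\]
Take $f=M'V+g$ and $f=Lg$. By \eqref{bil} for both weights, and by \eqref{W1}, this gives \eqref{W3}.
\end{proof}

\begin{lemma}\label{corr}
On microscopic functions, $L^{-1}$ is bounded from $|\cdot|_-$ to $|\cdot|_+$, and depends smoothly on $U$. Every $(U,\xi)$-derivative of $\sG(t,U)=(1-e^{tL})L^{-1}\CC$ is bounded in $|\cdot|_+$, uniformly in $t\ge0$. Moreover $|\sG-L^{-1}\CC|\lesssim e^{-ct}$.
\end{lemma}

\begin{proof}
Fix a small $\delta$. By \eqref{bil} and \eqref{W2}, the form $-\int g'W\,Lg$ is continuous and coercive on the microscopic functions with finite norm $|\cdot|_+$. The Lax-Milgram theorem solves $Lg=f$ up to a term $\psi/W$, with $\psi$ a collision invariant. That term is microscopic, so $\int\psi^2/W=0$ and $\psi=0$. The operator $L$ is smooth in $U$ by \eqref{bil}, hence so is its inverse. The same form shows that $e^{tL}$ decays exponentially on microscopic functions.

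A derivative $\pa_U^\alpha\sG$ solves $h_t=Lh+f$ with $h(0)=0$. The source $f$ consists of $\pa_U^\alpha\CC$ and of collision terms between derivatives of $M$ and lower derivatives of $\sG$. By \eqref{W2}, $\sup_t|h|\lesssim\sup_t|f|_-$. For every admissible $w$ there is an admissible weight dominating $\lr\xi w$. So induction on $|\alpha|$, for all admissible weights at once, bounds $|\pa_U^\alpha\sG|_+$. By Galilean invariance, $\nabla_\xi\sG=-\nabla_u\sG$.
\end{proof}

\end{document}
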